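\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf The Sharp Arithmetic Transition for Multi-Frequency Schr\"odinger Operators with Prevalent Analytic Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the almost Mathieu operator, singular continuous spectrum gives way to Anderson localization where the Lyapunov exponent $L$ passes the exponential rate $\beta$ of rational approximation of the frequency. For analytic potentials with several frequencies the location of this transition has been unknown. We determine it for prevalent real analytic potentials on $\T^d$, $d\ge2$, and every rationally independent frequency vector. It occurs at $L=\beta$, where $\beta$ measures simultaneous approximation only.
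\end{abstract}

\section{Introduction}

The $d$-frequency quasi-periodic Schr\"odinger operator acts on $\ell^2(\Z)$ by
\begin{equation}\label{H}
(H_{v,\alpha,x}u)(m)=u(m+1)+u(m-1)+v(x+m\alpha)u(m).
\end{equation}
Here $v:\T^d\to\mathbb R$ is the potential, $\alpha\in\T^d$ the frequency vector and $x\in\T^d$ the phase. It models an electron in a chain modulated by $d$ incommensurate periods. We always take $1,\alpha_1,\dots,\alpha_d$ linearly independent over $\mathbb Q$, and we write $L(E)$ for the Lyapunov exponent.

Anderson localization on a set of energies means that the spectrum in this set is pure point and the eigenfunctions decay exponentially. Positivity of $L$ does not imply it, because the potential may repeat itself almost exactly \cite{G}. The strength of the repetitions is
\begin{equation}\label{beta}
\beta=\beta(\alpha)=\limsup_{q\to\infty}\frac{-\ln\|q\alpha\|}{q},
\end{equation}
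where $\|\cdot\|$ is the distance to the integer lattice in the maximum norm.

For $d=1$ the competition between $L$ and $\beta$ is well studied. Consider $v=2\lambda\cos2\pi x$ and typical phases. Localization was proved for $\ln|\lambda|>\frac{16}9\beta$ by Avila and Jitomirskaya \cite{AJ}, and for $\ln|\lambda|>\frac32\beta$ by Liu and Yuan \cite{LY}. The sharp range $\ln|\lambda|>\beta$ was reached by Avila, You and Zhou \cite{AYZ} and by Jitomirskaya and Liu \cite{JL1}, and all phases are treated in \cite{JL2}. Whether the threshold $L=\beta$ is universal is a long-standing problem. It has been confirmed for energies of acceleration one \cite{GJ1} and for monotone potentials \cite{JK}. For Diophantine frequencies, Ge and Jitomirskaya \cite{GJ2} recently proved localization on $\{L>0\}$ for all analytic potentials. All these results concern one frequency.

For $d\ge2$, Gordon's argument still excludes eigenvalues from $\{L<\beta\}$, but much less is known about localization. After the perturbative work \cite{CSi}, Bourgain and Goldstein \cite{BG,B1} proved it for analytic $v$ with positive Lyapunov exponent and almost every $\alpha$. Their exceptional set of frequencies is not explicit, and it contains every $\alpha$ with $\beta>0$. Chan \cite{Ch} and Chulaevsky \cite{C} obtained localization by varying the potential, and Chulaevsky and Sodin \cite{CSo} did so with Gaussian potentials on $\T^d$. Those results need large coupling and conditions of Diophantine type. To our knowledge, the literature contains no sharp arithmetic threshold for analytic potentials with $d\ge2$. It is not even clear which exponent should appear, since the small divisors $\|k\cdot\alpha\|$, $k\in\Z^d$, can be arbitrarily small while $\beta(\alpha)=0$.

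We solve this problem for prevalent potentials. For $\rho>0$ let $C^\omega_\rho$ be the Banach space of real functions on $\T^d$ with $\sum_k|\hat v(k)|e^{\rho|k|}<\infty$. A subset is \emph{prevalent} \cite{HSY} if it contains a Borel set all of whose translates have full measure for some Borel probability measure. For a solution $u$ put $U(m)=(u(m),u(m-1))^{T}$.

\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $d\ge2$ and $\rho>0$, and let $\alpha\in\T^d$ be any rationally independent vector. For prevalent $v\in C^\omega_\rho$ and almost every $x$, the following hold.
\begin{enumerate}
\item[(i)] The spectrum of $H_{v,\alpha,x}$ in $\{E:0<L(E)<\beta\}$ is purely singular continuous.
\item[(ii)] $H_{v,\alpha,x}$ has Anderson localization on $\{E:L(E)>\beta\}$. Each eigenfunction with energy in this set satisfies
\begin{equation}\label{rates}
\limsup_{m\to\pm\infty}\frac{\ln\|U(m)\|}{|m|}=-(L(E)-\beta),\qquad
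\liminf_{m\to\pm\infty}\frac{\ln\|U(m)\|}{|m|}=-L(E).
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) holds for all $v$ and $x$ by known arguments; the new assertion is (ii). It requires neither large coupling nor any lower bound on $\|k\cdot\alpha\|$. If $\beta<\infty$, the region in (ii) is the whole line for large multiples of any nonconstant analytic potential \cite{B2}.

Some restriction on $v$ is necessary. Take $d=2$, $\alpha_2$ Diophantine, $\beta(\alpha_1)=\infty$, and $v=2\lambda\cos2\pi x_1$ with $\lambda>1$. Then $L>0=\beta(\alpha)$, yet there are no eigenvalues. The theorem does not decide the question for a prescribed potential, such as a sum of cosines, and it says nothing about $L=\beta$.

Let us compare the proof with the earlier methods. The issue is always to prevent two distant intervals from having almost the same eigenvalue. For the cosine potential this is done by Lagrange interpolation of the determinant along the orbit \cite{J,AJ}. For general potentials, \cite{BG,B1} use large deviation estimates and remove frequencies. Neither tool is available here.

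We interpolate the potential instead. If a trigonometric polynomial is larger on one piece of the orbit than on another, then adding it to $v$ moves the spectra of the two pieces relative to each other. Its analytic norm is the price of this motion. For $d\ge2$, interpolation at $n$ consecutive points of the orbit costs only $e^{o(n)}$, apart from simultaneous resonances. A single harmonic with $\|k\cdot\alpha\|$ small acts along the orbit as a weak electric field, and this handles the simultaneous resonances with the sharp constant. These facts bound the number of eigenvalues near $E$ at every exponential resolution. The Thouless formula turns the bounds into lower bounds for determinants.

In \S2 we state a more precise theorem and collect the facts about determinants. The arithmetic of the orbit is treated in \S3, and eigenvalues are counted in \S4. In \S5 we estimate solutions at non-resonant and resonant scales. An induction in \S6 finishes the proof.

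\section{Preliminaries and some known results}

Let $\Z^d_+$ contain exactly one of $\pm k$ for each $k\neq0$, and let $\xi_k,\xi_k'$ be independent standard Gaussian variables. The function
\[
g(y)=\sum_{k\in\Z^d_+}e^{-2\rho|k|}\big(\xi_k\cos2\pi k\cdot y+\xi'_k\sin2\pi k\cdot y\big)
\]
belongs to $C^\omega_\rho$ almost surely. The Main Theorem will be deduced from the following statement, in which the phase is arbitrary.

\begin{theorem}\label{precise}
Let $d\ge2$, $\beta<\infty$, $v_0\in C^\omega_\rho$ and $x\in\T^d$. Almost surely, $v=v_0+g$ has the following property. If $L(E)>\beta$, and $u\ne0$ solves $H_{v,\alpha,x}u=Eu$ with $\sup_m|u(m)|/(1+|m|)<\infty$, then \eqref{rates} holds.
\end{theorem}

The law of $g$ is translation invariant, so we may take $x=0$. We write $H=H_{v,\alpha,0}$ and $L=L(E)$. Intervals are finite intervals of $\Z$, and $I\alpha=\{m\alpha:m\in I\}\subset\T^d$. Vectors in $\Z^d$ and $\mathbb R^d$ carry the maximum norm $|\cdot|$, and $e(t)=e^{2\pi it}$.

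The transfer matrices are
\[
T_n(y)=S(y+(n-1)\alpha)\cdots S(y),\qquad S(y)=\begin{pmatrix}E-v(y)&-1\\1&0\end{pmatrix},
\]
so that $U(m+n)=T_n(m\alpha)U(m)$. By unique ergodicity \cite{F}, for every $\eps>0$,
\begin{equation}\label{furman}
\sup_y\|T_n(y)\|\le C_\eps e^{(L+\eps)n}.
\end{equation}
The next lemma is the sharp form of Gordon's argument; compare \cite{AYZ}.

\begin{lemma}\label{gordon}
Let $u\ne0$ solve $Hu=Eu$ and tend to $0$ at $\pm\infty$. Then for every $\eps>0$ and all large $q$ we have $\|U(\pm q)\|\ge e^{-(L+\eps)q}/\|q\alpha\|$.
\end{lemma}

\begin{proof}
Let $T=T_q(0)$. By \eqref{furman} and telescoping, $\|T_q(\pm q\alpha)-T\|\le\vartheta:=\|q\alpha\|e^{(L+\eps/2)q}$ for large $q$. The inverses obey the same bound, since the determinants are $1$. Applying $T+T^{-1}=(\tr T)\,\mathrm{Id}$ to $U(0)$ and to $U(q)$ gives
\[
|\tr T|\le\vartheta+o(1),\qquad \|U(0)\|\le(|\tr T|+\vartheta)\|U(q)\|+\|U(2q)\|.
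\]
Hence $\|U(0)\|\le2\vartheta\|U(q)\|+o(1)$. The case of $-q$ is symmetric.
\end{proof}

Let $H_I$ be the restriction of $H$ to $I$, and let $P_I=\det(E-H_I)$, with $P_\emptyset=1$. Put
\[
\Delta_I=L|I|-\ln|P_I|,\qquad \tau_I=\ln^+\frac1{\dist(E,\sigma(H_I))}.
\]
For $m\in I=[a,b]$, Cramer's rule reads $P_Iu(m)=P_{[m+1,b]}u(a-1)+P_{[a,m-1]}u(b+1)$. The determinants are entries of transfer matrices. So, when $P_I\neq0$, \eqref{furman} gives
\begin{equation}\label{green}
|u(m)|\le C_\eps e^{\Delta_I+\eps|I|}\big(e^{-L(m-a)}|u(a-1)|+e^{-L(b-m)}|u(b+1)|\big).
\end{equation}

\begin{definition}
Let $N_I(s)$ be the number of eigenvalues of $H_I$ in $[E-e^{-s},E+e^{-s}]$. We call $I$ \emph{$s$-resonant} if $N_I(s)\ge1$. Let $R_I(s)$ be the largest number of pairwise disjoint $s$-resonant subintervals of $I$, and let $R_n=R_{[-n,n]}$.
\end{definition}

These quantities depend on $E$ and are nonincreasing in $s$. Sums over $s$ always run over integers. Put $\dd(I,J)=\dist(\sigma(H_I),\sigma(H_J))$. If $I$ and $J$ are $s$-resonant at the same energy, then $\dd(I,J)\le2e^{-s}$.

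Splitting statements like the following one also occur in the study of eigenvalue statistics \cite{K}.

\begin{lemma}\label{split}
$N_I(s)\le R_I(s)$.
\end{lemma}

\begin{proof}
Let $I=[a,b]$ be $s$-resonant, and let $c$ be minimal such that $[a,c]$ is $s$-resonant. By Cauchy interlacing, deleting the site $c$ lowers the number of eigenvalues in the window by at most one. Since $N_{[a,c-1]}(s)=0$, we get $N_{[c+1,b]}(s)\ge N_I(s)-1$. Now repeat with $[c+1,b]$.
\end{proof}

\begin{lemma}\label{thouless}
Fix $v$, $E$, $\eps>0$ and an integer $s_0\ge1$. There is a constant $C'$ such that, whenever $t\ge s_0$ and $N_I(t)\le1$,
\[
\Delta_I\le\eps|I|+C'+\sum_{s_0\le s\le t}N_I(s)+\tau_I .
\]
\end{lemma}

\begin{proof}
The function $\varphi(z)=\ln\max(|E-z|,e^{-s_0})$ is continuous, and
\[
\ln|P_I|=\tr\varphi(H_I)-\int_{s_0}^\infty N_I(s)\,ds .
\]
By unique ergodicity, $|I|^{-1}\tr\varphi(H_I)\to\int\varphi\,d\mathcal N$ as $|I|\to\infty$, uniformly in the position of $I$. Here $\mathcal N$ is the density of states. The Thouless formula $L=\int\ln|E-z|\,d\mathcal N(z)$ (see \cite{CFKS}) shows that the limit is at least $L$. The integral of $N_I$ is at most $\sum_{s\ge s_0}N_I(s)$. The terms with $s>t$ are at most $1$, and they vanish for $s>\tau_I$.
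\end{proof}

Randomness enters only through a two-interval Wegner estimate, proved by the usual monotonicity argument (cf.\ \cite{St}). For a trigonometric polynomial put
\[
\|W\|_*=\sum_k|\hat W(k)|e^{2\rho|k|}.
\]
This norm is submultiplicative and invariant under translation and complex conjugation.

\begin{lemma}\label{wegner}
Let $W$ be a real trigonometric polynomial with $\min_{I\alpha}W-\max_{J\alpha}W\ge w>0$. Then, for $v=v_0+g$,
\[
\PP\big(\dd(I,J)\le t\big)\le |I||J|\,t\,\|W\|_*/w .
\]
\end{lemma}

\begin{proof}
Expand $\tilde W=W-\hat W(0)$ in the functions $e^{-2\rho|k|}\cos2\pi k\cdot y$ and $e^{-2\rho|k|}\sin2\pi k\cdot y$. The coefficient vector has Euclidean length $\sigma\le\|W\|_*$. Thus $g=g'+\zeta\tilde W/\sigma$, where $\zeta$ is a standard Gaussian independent of $g'$. Fix $g'$. By the min-max principle, the $i$-th eigenvalue of $H_I$ minus the $j$-th eigenvalue of $H_J$ increases in $\zeta$ at rate at least $w/\sigma$. So it lies in $[-t,t]$ with probability at most $t\sigma/w$. Sum over $i$ and $j$.
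\end{proof}

\section{Arithmetic of the orbit}

A \emph{fraction} is a vector $p/q$ with $p\in\Z^d$, $q\ge1$ and $\gcd(p_1,\dots,p_d,q)=1$. Its \emph{error} is $\delta=|q\alpha-p|$. Two distinct fractions satisfy
\begin{equation}\label{two}
1\le|qp'-q'p|\le q\delta'+q'\delta .
\end{equation}

\begin{definition}
A fraction is \emph{active at scale $n$} if $q<n$ and $n\delta<\frac12$. By \eqref{two} there is at most one. Put
\[
\omega(n)=\frac1q\Big(1+\ln\frac1{n\delta}\Big)
\]
if there is an active fraction, and $\omega(n)=0$ otherwise.
\end{definition}

The active denominator tends to infinity with $n$. Moreover, \eqref{two} shows that
\begin{equation}\label{omq}
\omega(q)=0\quad\text{whenever $p/q$ is active at some scale.}
\end{equation}

The first lemma replaces the estimates for products of sines in \cite{AJ}.

\begin{lemma}\label{logsum}
Let $|J|\le n$, $y\in\T^d$ and $0<r\le\frac1{16}$. Let $m_*\in J$ minimize $\|y-m\alpha\|$. Then
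\[
\sum_{m\in J\setminus\{m_*\}}\ln^+\frac r{\|y-m\alpha\|}\le(16r+\omega(n))\,n .
\]
\end{lemma}

\begin{proof}
Let $\nu(t)$ count the $m\in J$ with $\|y-m\alpha\|\le t$. The sum equals $\int_0^r(\nu(t)-1)_+\,dt/t$. Fix $t\le r$, and let $q\ge1$ be minimal with $\delta:=\|q\alpha\|\le2t$. By minimality, $\delta$ is the error of a fraction $p/q$. Counted integers are at least $q$ apart. So $\nu\le1$ if $q\ge n$, and $\nu-1\le n/q\le8nt$ if $q\ge1/(8t)$.

Assume now $q<n$ and $q<1/(8t)$. Suppose two counted integers differ by $m$, where $0<m\le1/(2\delta)$. Then $|m\alpha-p'|\le2t$ for some $p'\in\Z^d$, and $|qp'-mp|\le m\delta+2tq<1$. Hence $(m,p')=j(q,p)$ with $j\delta\le2t$. Thus an interval of diameter at most $1/(2\delta)$ contains at most $1+2t/\delta\le4t/\delta$ counted integers.

If $n\delta\ge\frac12$, then $J$ is covered by at most $4n\delta$ such intervals, and $\nu\le16nt$. Otherwise $p/q$ is the active fraction at scale $n$, and $\nu-1\le\min(n/q,2t/\delta)$. It remains to note that
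\[
\int_0^{1/(8q)}\min\Big(\frac nq,\frac{2t}\delta\Big)\frac{dt}t\le\frac nq\Big(1+\ln^+\frac1{4n\delta}\Big)\le n\,\omega(n).\qedhere
\]
\end{proof}

The next lemma shows that Lagrange interpolation along the orbit is cheap when $d\ge2$.

\begin{lemma}\label{interp}
Let $\eps>0$ and let $n$ be large. If $|J|\le n$ and $y\notin J\alpha$, there is a trigonometric polynomial $F$ with $F(y)=1$, $F=0$ on $J\alpha$, and
\[
\|F\|_*\le e^{(\eps+\omega(n))n}/\dist(y,J\alpha).
\]
\end{lemma}

\begin{proof}
Fix a small $\eta\le\frac1{16}$ and an integer $D\ge d/\eta^2$, and put $b=D^2$. Since $(D+1)^d>b$, there is
\[
f(z)=\sum_{k\in\{0,\dots,D\}^d}c_ke(k\cdot z),\qquad\sum|c_k|=1,
\]
which vanishes at $m\alpha$ for $0\le m<b$. We have $|f|\le1$. Mahler's inequality \cite{M} states that $\sum|c_k|\le2^{dD}\exp\int_{\T^d}\ln|f|$. Hence the closed set $Z=\{|f|\le e^{-\eta b}\}$ has measure at most $dD\ln2/(\eta b)<\eta$.

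Divide $J$ into consecutive blocks $[a,a+b-1]$ and a remainder of fewer than $b$ sites. Call a block good if $y-a\alpha\notin Z$. The translation by $b\alpha$ is uniquely ergodic. So for large $n$, uniformly in $y$ and $J$, at most $2\eta n$ sites of $J$ lie outside good blocks.

We define $F$ as a product. Each good block contributes $f(z-a\alpha)/f(y-a\alpha)$, of norm at most $e^{2\rho D+\eta b}$. Each remaining site $m$ contributes
\[
\frac{e(z_i)-e(m\alpha_i)}{e(y_i)-e(m\alpha_i)},\qquad\text{where }\|y_i-m\alpha_i\|=\|y-m\alpha\|,
\]
of norm at most $e^{2\rho}/\|y-m\alpha\|$. By Lemma \ref{logsum} with $r=\eta$,
\[
\ln\|F\|_*\le n\Big(\frac{2\rho}D+\eta\Big)+2\eta n\Big(2\rho+\ln\frac1\eta\Big)+(16\eta+\omega(n))n+\ln\frac1{\dist(y,J\alpha)} .
\]
Choose $\eta$ small in terms of $\eps$.
\end{proof}

Near a fraction, a harmonic of low degree already detects the error.

\begin{lemma}\label{stark}
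For every fraction with $\delta\le\frac12$ and $q$ large, there is $k\in\Z^d$ with
\[
|k|=o(q),\qquad q^{-d}\delta\le\|k\cdot\alpha\|\le\delta .
\]
\end{lemma}

\begin{proof}
The lattice $\Gamma=\{k\in\Z^d:k\cdot p\in q\Z\}$ has index at most $q$. Let $1\le\lambda_1\le\dots\le\lambda_d$ be its successive minima. Put $h=\alpha-p/q$, so $|h|=\delta/q$. Each $k\in\Gamma$ has $\|k\cdot\alpha\|\le d|k|/q$, and therefore $\lambda_1\to\infty$ as $q\to\infty$. Minkowski's second theorem gives $\lambda_1\cdots\lambda_d\le q$. Since $d\ge2$, we get $\lambda_d=o(q)$.

Take linearly independent $k_1,\dots,k_d\in\Gamma$ of norm at most $\lambda_d$. Then $\|k_i\cdot\alpha\|=|k_i\cdot h|\le\delta$. By Cramer's rule,
\[
|h|\le d!\,\lambda_d^{d-1}\max_i|k_i\cdot h|\le q^{d-1}\max_i|k_i\cdot h|.\qedhere
\]
\end{proof}

Let $\gamma(K)=\min_{0<|k|\le K}\|k\cdot\alpha\|$. By Dirichlet's theorem, $\gamma(K)\le K^{-d}\le K^{-2}$ for integers $K\ge1$. We call
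\[
n_1=\lfloor1/(8\gamma(K))\rfloor,\qquad K\ge3,
\]
a \emph{base scale}. There are arbitrarily large base scales, and $\frac1{16}\le n_1\gamma(K)\le\frac18$. The induction will start at one of them.

\begin{lemma}\label{base}
If $n_1$ is a base scale and $1\le q\le n_1$, then $n_1\|q\alpha\|\ge1/(16d)$. Consequently, for each $\eps>0$ and each large base scale $n_1$:
\begin{enumerate}
\item[(a)] $\omega(n_1)\le\eps$;
\item[(b)] if $n\ge n_1$ and $\omega(n)>\eps$, the active denominator at scale $n$ exceeds $n_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(K)=\|k\cdot\alpha\|$ with $0<|k|\le K$. Suppose $\delta=|q\alpha-p|<\gamma/d$ for some $p\in\Z^d$. Then $\|q\alpha_1\|<\gamma$, so $q>K$. Hence $|k\cdot\alpha-k\cdot p/q|\le dK\delta/q<\gamma$. Thus $k\cdot p/q$ is not an integer, and $1/q<2\gamma\le1/(4n_1)$. This is a contradiction, and the first assertion follows.

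For (a), we get $\omega(n_1)\le(1+\ln16d)/q$ if $p/q$ is active. In (b) we have $n_1\delta\le n\delta<e^{1-\eps q}<1/(16d)$. In both cases we used that $q$ is large.
\end{proof}

The last lemma is a maximal inequality. It lets us control all scales at once, at a fixed phase.

\begin{lemma}\label{maximal}
For $0<\eta<\frac14$ there are integers $m_1,\dots,m_P$, with $P\le\eta^{-d}$, having the following property. Let $\chi,\chi^*\ge0$ be functions on $\Z$ such that $\chi(m)\le\chi^*(m')$ whenever $\|(m-m')\alpha\|\le\eta$. Then
\[
\sum_{|m|\le n}\chi(m)\le7\cdot3^d\,n\sum_{i=1}^P\frac{\chi^*(m_i)}i\qquad\text{for all }n\ge1 .
\]
\end{lemma}

\begin{proof}
Go through $0,1,-1,2,-2,\dots$, and keep $m$ if $m\alpha$ is at distance more than $\eta$ from all points kept so far. Comparing volumes gives $P\le\eta^{-d}$. Let $P_n$ be the number of integers kept from $[-n,n]$, and let $Y=\{r\in\Z:|r|\le2n,\ \|r\alpha\|\le\eta\}$.

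The sets $m_i+Y$, $i\le P_n$, cover $[-n,n]$. So the left side is at most $|Y|\sum_{i\le P_n}\chi^*(m_i)$. These sets lie in $[-3n,3n]$, and no integer belongs to more than $3^d$ of them. Hence $|Y|\le3^d(6n+1)/P_n$.
\end{proof}

We use it in the following form. Suppose that for each large integer $s$ we have random $\{0,1\}$-valued functions $\chi,\chi^*$, with $\PP(\chi^*(m)=1)\le e^{-s/2}$ for all $m$. Suppose they are related as in the lemma, with $\eta=e^{-2s}$, whenever $\Lip v\le e^s$. The sum over $i$ has expectation $O(se^{-s/2})$. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for all large $s$,
\begin{equation}\label{rare}
\sum_{|m|\le n}\chi(m)\le e^{-s/4}n\qquad\text{for all }n\ge1 .
\end{equation}
The same holds simultaneously for polynomially many (in $s$) pairs $\chi,\chi^*$.

\section{Counting resonant intervals}

In this section $v=v_0+g$ and $\beta<\infty$. The theorems hold for all energies simultaneously. We proceed in three steps: first a single window, then the use of a single harmonic, and finally the comparison with an interval at the origin.

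\medskip\noindent\textbf{Step 1: One window.}
Let $n$ be large with $\omega(n)\le\eps$, let $|J|\le n$, and let $I$ be disjoint from $J$. For $m\in I$ let $F_m$ be the polynomial of Lemma \ref{interp} with $y=m\alpha$. Then $W=\sum_{m\in I}|F_m|^2$ vanishes on $J\alpha$ and is at least $1$ on $I\alpha$. Lemma \ref{wegner} gives
\begin{equation}\label{sep}
\PP\big(\dd(I,J)\le t\big)\le|I|^2|J|\,t\,e^{4\eps n}\dist(I\alpha,J\alpha)^{-2}.
\end{equation}

\begin{theorem}\label{window}
Let $\eps>0$. Almost surely, for all large $n$ with $\omega(n)\le\eps$, every interval $\Lambda\subset[-n,n]$ with $|\Lambda|\le n$ satisfies $R_\Lambda(10\eps n)\le1$.
\end{theorem}

\begin{proof}
Let $q$ minimize $\delta=\|q\alpha\|$ over $0<q<n$. Either $\delta\ge1/(2n)$, or $q$ is the active denominator and $n\delta\ge e^{-\eps q}$. In both cases $\delta\ge e^{-2\eps n}$. So disjoint $I,J\subset\Lambda$ have $\dist(I\alpha,J\alpha)\ge e^{-2\eps n}$. By \eqref{sep},
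\[
\PP\big(\dd(I,J)\le2e^{-10\eps n}\big)\le2n^3e^{-2\eps n}.
\]
There are $O(n^4)$ pairs, and the Borel--Cantelli lemma applies.
\end{proof}

\noindent\textbf{Step 2: One harmonic.}
Let $\gamma=\|k\cdot\alpha\|$ and $c\in\Z$. For a suitable sign, $W(y)=\pm\sin2\pi k\cdot(y-c\alpha)$ satisfies $W(m\alpha)=\sin2\pi\gamma(m-c)$. This increases at rate at least $\gamma$ on $|m-c|\le1/(8\gamma)$. So for disjoint intervals $I,J$ in that range, Lemma \ref{wegner} gives
\begin{equation}\label{field}
\PP\big(\dd(I,J)\le t\big)\le\frac{|I||J|\,t\,e^{2\rho|k|}}{\gamma\,\dist(I,J)} .
\end{equation}

The first consequence is the source of the sharp constant.

\begin{theorem}\label{cells}
Let $\eps>0$. Almost surely, for every fraction with $q$ large and $\delta\le e^{-\eps q}$, the interval $Q=\{m:|m|<q/2\}$ satisfies
\[
\dd(Q,Q+jq)>2\delta e^{-\eps q}\qquad\text{for }0<|j|\le\frac1{16q\delta}.
\]
\end{theorem}

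\begin{proof}
Take $k$ from Lemma \ref{stark} and $c=0$. The intervals lie in $|m|\le1/(8\delta)\le1/(8\gamma)$, and $\dist(Q,Q+jq)\ge|j|$. By \eqref{field}, the inequality fails for a given $j$ with probability at most $2q^{d+2}e^{-\eps q+o(q)}/|j|$. The sum of $1/|j|$ is $O(\ln(1/\delta))$, which is $O(q)$ since $\beta<\infty$. The total is summable over $q$.
\end{proof}

Put $\kappa=1/(100\rho)$.

\begin{theorem}\label{harm}
There is an absolute constant $C$ such that, almost surely, the following holds for all large integers $s$. If $0<|k|\le\kappa s$ and $\gamma=\|k\cdot\alpha\|$, then
\[
R_n(s)\le C\big(1+n\gamma+ns^{-2}\big)\qquad\text{for all }n\ge e^{-s/8}/\gamma .
\]
\end{theorem}

\begin{proof}
The claim is trivial if $\gamma>\frac1{16}$. Otherwise put
\[
M=\Big\lfloor\min\Big(\frac1{8\gamma},\ \max\big(s^2,e^{-s/8}/\gamma\big)\Big)\Big\rfloor,\qquad r=\max(4,M/s^2).
\]
Then $\frac12e^{-s/8}\le M\gamma\le\frac18$ and $1/M\le16\gamma+2s^{-2}$.

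Set $\chi(m)=1$ if, for some energy, the window $[m-M,m+M]$ contains at least $r$ disjoint $s$-resonant intervals, and $\chi(m)=0$ otherwise. Define $\chi^*$ in the same way with $2e^{-s}$ in place of $e^{-s}$. Translating a window by $m'-m$ changes the potential by at most $\Lip v\,\|(m-m')\alpha\|$. So $\chi$ and $\chi^*$ are related as required for \eqref{rare}.

Suppose $\chi^*(m)=1$. Then some $h\ge r/2$ of the disjoint intervals have length at most $6M/r\le6s^2$. Pair each of the first $\lceil h/3\rceil$ of these with each of the last $\lceil h/3\rceil$. We obtain at least $r^2/36\ge M^2/(36s^4)$ pairs $I,J$ in the window with
\[
|I|,|J|\le6s^2,\qquad\dist(I,J)\ge r/12,\qquad\dd(I,J)\le4e^{-s}.
\]
Only $O(M^2s^4)$ pairs in the window meet the first two conditions. We have $\gamma r\ge e^{-s/8}/(2s^2)$ and $e^{2\rho|k|}\le e^{s/50}$. So by \eqref{field}, each such pair meets the third condition with probability $O(s^6e^{-0.85s})$. Markov's inequality yields $\PP(\chi^*(m)=1)\le e^{-s/2}$ for large $s$. Thus \eqref{rare} holds for all admissible $k$.

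Let $n\ge M$. There are $2M+1$ tilings of $\Z$ by windows, and the windows meeting $[-n,n]$ have centres in $[-2n,2n]$. By \eqref{rare}, in one of the tilings those with $\chi=1$ contain at most $2ne^{-s/4}$ sites in total. Each of the other $O(n/M)$ windows contains fewer than $r$ disjoint $s$-resonant intervals. In a disjoint family, each boundary between windows is crossed by at most one interval. Hence
\[
R_n(s)\le Cn(r+1)/M+2ne^{-s/4}\le Cn\big(1/M+s^{-2}\big).
\]
Finally, if $e^{-s/8}/\gamma\le n<M$, then $M\le s^2$ and $R_n(s)\le R_M(s)\le C$.
\end{proof}

\noindent\textbf{Step 3: Comparison with the origin.}
Theorem \ref{harm} is of no use when $\|k\cdot\alpha\|$ is too small compared with $1/n$. At such scales we use the fact that the energy is already resonant at the origin. For an integer $B\ge1$ put $\eps_B=1/(1000B)$.

\begin{theorem}\label{origin}
Almost surely, the following holds for all large integers $s$ with $\omega(2Bs+1)\le\eps_B$. If $J=[-Bs,Bs]$ is $s$-resonant, then for all $n\ge Bs$,
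\[
R_n(s)\le4ns^{-2}+3\,\#\{r\in\Z:|r|\le2n,\ \|r\alpha\|\le e^{-s/10}\}.
\]
\end{theorem}

\begin{proof}
Set $\chi(m)=1$ if some interval $I$ with left endpoint $m$ satisfies
\[
|I|\le s^2,\qquad\dist(I\alpha,J\alpha)\ge e^{-s/10},\qquad\dd(I,J)\le2e^{-s},
\]
and $\chi(m)=0$ otherwise. Define $\chi^*$ with $\frac12e^{-s/10}$ and $4e^{-s}$ instead. Apply \eqref{sep} at the scale $2Bs+1\le3Bs$. It gives
\[
\PP(\chi^*(m)=1)=O\big(s^7e^{-s+0.012s+s/5}\big)\le e^{-s/2},
\]
so \eqref{rare} holds.

Consider a disjoint family of $s$-resonant intervals in $[-n,n]$. At most $3n/s^2$ of them are longer than $s^2$. Among the others, those with $\dist(I\alpha,J\alpha)\ge e^{-s/10}$ have $\chi=1$ at their left endpoint. There are at most $ne^{-s/4}\le n/s^2$ of these.

Every remaining interval meets $r+J$ for some $|r|\le2n$ with $\|r\alpha\|\le e^{-s/10}$. For a given $r$, at most two intervals meet $r+J$ without being contained in it. If $I\subset r+J$ is $s$-resonant, then $I-r\subset J$ is $(s/11)$-resonant, because $v$ is Lipschitz. Theorem \ref{window} gives $R_J(s/11)\le1$, since $10\eps_B(2Bs+1)<s/11$. So at most one interval of the family is contained in $r+J$.
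\end{proof}

\section{Decay at non-resonant and resonant scales}

Fix $v$ for which the four theorems of \S4 hold for all rational $\eps>0$ and all $B$. From here on the argument is deterministic. Fix $E$ and $u$ as in Theorem \ref{precise}, and $m_0\in\{0,1\}$ with $u(m_0)\ne0$.

The parameters are chosen in the following order:
\begin{itemize}
\item an integer $B\ge1$, to be specified in \S6;
\item a rational $\eps<1/(100B)$, small in terms of $d,\rho,L,\beta$;
\item a large integer $s_0\ge1/\eps$;
\item a large base scale $n_1$, with its associated integer $K$.
\end{itemize}
Constants $C,C_0,C_1$ depend only on $d,\rho,L$, and not on $B$ or $\eps$. Constants such as $C_\eps$ and $C'$, and polynomial factors, are absorbed because $n_1$ is large.

We call a scale $n\ge n_1$ \emph{non-resonant} if $\omega(n)\le\eps$, and \emph{resonant} otherwise.

\begin{lemma}\label{sum}
Let $n\ge n_1$ be non-resonant. Suppose that $[-Bs,Bs]$ is $s$-resonant for every integer $s$ with $10\eps n_1<s\le10\eps n$. Then
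\begin{equation}\label{SB}
\sum_{s_0\le s\le10\eps n}R_n(s)\le C_0\,\eps n .
\end{equation}
\end{lemma}

\begin{proof}
Terms of size $C(1+ns^{-2})$ add up to at most $C(\eps n+n/s_0)\le C\eps n$. It suffices to bound the other terms, and we distinguish three cases.

\emph{Case 1: $s\le10\eps n_1$.} Apply Theorem \ref{harm} to a vector realizing $\gamma=\gamma(K')$, where $K'=\min(K,\lfloor\kappa s\rfloor)$. This is allowed because $n\gamma\ge n_1\gamma(K)\ge\frac1{16}$. Also $\gamma\le1/n_1+Cs^{-2}$. The terms $n/n_1$ add up to at most $10\eps n$.

\emph{Case 2: $s>10\eps n_1$ and $\omega(2Bs+1)\le\eps_B$.} Apply Theorem \ref{origin}, and cover $[-2n,2n]$ by five intervals of length at most $n$. In each of them, the integer $m$ with the smallest $\|m\alpha\|$ is counted for at most $10\eps n$ values of $s$. Any other $m$ is counted for at most $10\ln^+(r_0/\|m\alpha\|)$ values, where $r_0=e^{-(s_0-1)/10}\le\eps$. By Lemma \ref{logsum} with $y=0$, the total is at most $C\eps n$.

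\emph{Case 3: $s>10\eps n_1$ and $\omega(2Bs+1)>\eps_B$.} Let $p/q$ be active at scale $2Bs+1$. Then $q$ is large, and
\begin{equation}\label{case3}
q\le2Bs<n,\qquad s\delta\le e^{1-\eps_Bq}.
\end{equation}
The vector $k$ of Lemma \ref{stark} has $|k|=o(q)$, so $|k|\le\kappa s$. Put $\gamma=\|k\cdot\alpha\|$.

Suppose $n\gamma<e^{-s/8}$. Then $n\delta\le q^de^{-s/8}\le e^{-s/9}$. So $p/q$ is active at scale $n$, and $\omega(n)\ge s/(9q)\ge1/(18B)>\eps$. This is excluded. Therefore Theorem \ref{harm} applies, and the term to be bounded is $n\gamma\le n\delta$.

By \eqref{case3}, a given $q$ occurs for at most $e^{1-\eps_Bq}/\delta$ values of $s$. The total is at most $n\sum e^{1-\eps_Bq}$, summed over large $q$. This is less than $\eps n$.
\end{proof}

\begin{theorem}\label{nonres}
Let $n\ge n_1$ be non-resonant and let \eqref{SB} hold. Then
\[
|u(m)|\le e^{-L|m|+C_1\eps n}\qquad\text{for }|m|\le n/4 .
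\]
\end{theorem}

\begin{proof}
Let $\Lambda=\{m:|m|<n/2\}$. Theorem \ref{window} gives $R_\Lambda(10\eps n)\le1$. By Lemmas \ref{split} and \ref{thouless},
\begin{equation}\label{def1}
\Delta_I\le(C_0+2)\eps n+\tau_I\qquad\text{for }I\subset\Lambda .
\end{equation}
Let $J=[-\ell,\ell]$ with $\ell=\lceil(C_0+15)\eps n/L\rceil$. Apply \eqref{green} on $J$ at $m_0$. Since $u$ grows at most linearly, we get $\Delta_J\ge L\ell-2\eps n$. Then \eqref{def1} gives $\tau_J>10\eps n$.

Consequently $I=\Lambda\cap(\ell,\infty)$ is not $10\eps n$-resonant, and $\Delta_I\le C\eps n$. For $\ell<m\le n/4$, \eqref{green} on $I$ yields
\[
|u(m)|\le e^{C\eps n}\big(e^{-L(m-\ell)}+e^{-L(n/2-m)}\big),
\]
which is the claim. Negative $m$ are symmetric. For $|m|\le\ell$ the linear bound on $u$ suffices.
\end{proof}

At a resonant scale we use two devices from the almost Mathieu case. One is to prove decay at the full rate $L$ between consecutive multiples of $q$, and to insert it at the ends of a box containing a resonance, as in \cite{LY}. The other is the recursion for the local maxima of $|u|$ from \cite{JL1}.

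\begin{theorem}\label{res}
Let $n\ge n_1$ be resonant, with active fraction $p/q$. Suppose that \eqref{SB} holds at the scale $q$. Then
\[
|u(m)|\le e^{-(L-\beta)|m|+C\eps n}\qquad\text{for }|m|\le n/4 .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{base} we have $n_1<q<n$, and $n\delta<e^{1-\eps q}$. Put $j_*=\lfloor n/q\rfloor\ge1$ and $t=\eps q/2$.

For $|j|\le j_*+1$ we have $\|jq\alpha\|\le e^{-\eps q}$. Since $v$ is Lipschitz, every interval $I$ satisfies
\begin{equation}\label{shift}
N_{I+jq}(s)\le N_I(s-1)\qquad\text{for }s\le t .
\end{equation}
By \eqref{omq}, Theorem \ref{window} applies at the scale $q$ with $\eps/40$ in place of $\eps$. It gives
\begin{equation}\label{one}
R_I(t-1)\le1\qquad\text{for }I\subset[-q,q],\ |I|\le q .
\end{equation}
For such $I$, we combine \eqref{shift}, \eqref{one}, \eqref{SB} and Lemmas \ref{split} and \ref{thouless}, the latter with $s_0+1$. The result is
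\begin{equation}\label{def2}
\Delta_{I+jq}\le C\eps q+\tau_{I+jq}\qquad\text{for }|j|\le j_*+1 .
\end{equation}

\emph{Between multiples of $q$.} As in the previous proof, there is $\ell\le C\eps q$ such that $J=[-\ell,\ell]$ has $\tau_J>t$. Let $A=[\ell+1,q-\ell-1]$. The union $J\cup A$ is an interval of $q$ sites, so $A$ is not $(t-1)$-resonant by \eqref{one}. By \eqref{shift} and \eqref{def2}, $\Delta_{A+jq}\le C\eps q$. Put
\[
a_j=\max_{m\in J+jq}|u(m)| .
\]
For $|j|\le j_*+1$ and $jq\le m\le(j+1)q$, \eqref{green} on $A+jq$ gives
\begin{equation}\label{between}
|u(m)|\le e^{C\eps q}\big(e^{-L(m-jq)}a_j+e^{-L((j+1)q-m)}a_{j+1}\big).
\end{equation}
If $m$ lies in $J+jq$ or $J+(j+1)q$, this is immediate from $\ell\le C\eps q$.

\emph{At multiples of $q$.} Let $Q=\{m:|m|<q/2\}$ and $\tau_j=\tau_{Q+jq}$. Apply \eqref{green} and \eqref{def2} on $Q+jq$ at the points of $J+jq$. Estimate the boundary values $u(jq\pm\lceil q/2\rceil)$ by \eqref{between}. Each of the two operations gains a factor $e^{-Lq/2}$, up to $e^{C\eps q}$. Hence
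\begin{equation}\label{rec}
a_j\le e^{\tau_j-Lq+C\eps q}\max(a_{j-1},a_j,a_{j+1})\qquad\text{for }|j|\le j_* .
\end{equation}
We have $a_0\ge|u(m_0)|$, while $a_0$ and $a_{\pm1}$ are $O(q)$. So the case $j=0$ gives
\[
\tau_0\ge(L-C\eps)q>(\beta+2\eps)q\ge\ln(1/\delta)+\eps q .
\]
Since $j_*\le1/(16q\delta)$, Theorem \ref{cells} now forces
\[
\tau_j\le\ln(1/\delta)+\eps q\le(\beta+2\eps)q\qquad\text{for }0<|j|\le j_* .
\]
With $\mu=L-\beta-C\eps>0$, inequality \eqref{rec} becomes $a_j\le e^{-\mu q}\max(a_{j-1},a_{j+1})$ for these $j$. We iterate it and use $a_j=O(n)$ to obtain
\[
a_j=O\big(n\,e^{-\mu q\min(j,\;j_*+1-j)}\big)\qquad\text{for }0\le j\le j_*+1 .
\]

Let $0\le m\le n/4$ and $j=\lfloor m/q\rfloor$. Then $2j+1\le j_*$. So $a_j=O(ne^{-\mu qj})$ and $a_{j+1}=O(ne^{-\mu q(j+1)})$. By \eqref{between}, $|u(m)|=O(ne^{C\eps q}e^{-\mu m})$, which is the claim. Negative $m$ are symmetric.
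\end{proof}

\section{The proof of Theorem \ref{precise}}

\begin{proof}[Proof of Theorem \ref{precise}]
Put $\theta=(L-\beta)/2$, and fix an integer $B\ge\max(C_1/L,\,2/\theta)$. Choose $\eps,s_0,n_1$ as in \S5. We prove by induction on $|m|$ that
\begin{equation}\label{ind}
|u(m)|\le e^{-\theta|m|}\qquad\text{for }|m|\ge10B\eps n_1 .
\end{equation}

The scale $n_1$ is non-resonant by Lemma \ref{base}. For $n=n_1$ the hypothesis of Lemma \ref{sum} is empty. So Theorem \ref{nonres} gives
\begin{equation}\label{start}
|u(m)|\le e^{-L|m|+C_1\eps n_1}\qquad\text{for }|m|\le n_1/4 .
\end{equation}
By the choice of $B$, this proves \eqref{ind} for $|m|\le n_1/4$.

Let $|m|>n_1/4$, assume \eqref{ind} for all smaller values of $|m|$, and put $n=4|m|$. Take an integer $s$ with $10\eps n_1<s\le10\eps n$. Since $\eps<1/(100B)$, we have $10B\eps n_1<Bs+1<|m|$. Hence $|u(\pm(Bs+1))|\le e^{-2s}$. The restriction $u_J$ of $u$ to $J=[-Bs,Bs]$ therefore satisfies
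\[
\|(H_J-E)u_J\|\le2e^{-2s}\le e^{-s}\|u_J\| .
\]
So $J$ is $s$-resonant. By Lemma \ref{sum}, \eqref{SB} holds at every non-resonant scale in $[n_1,n]$.

If $n$ is non-resonant, apply Theorem \ref{nonres}. If $n$ is resonant, its active denominator $q$ lies in $(n_1,n)$ by Lemma \ref{base}, and the scale $q$ is non-resonant by \eqref{omq}. So Theorem \ref{res} applies. In both cases
\begin{equation}\label{final}
|u(m)|\le e^{-(L-\beta-C\eps)|m|}.
\end{equation}
For small $\eps$ this closes the induction. Thus \eqref{final} holds for all $|m|>n_1/4$.

Since $\eps$ is arbitrarily small, the upper limits in \eqref{rates} are at most $\beta-L$. By Lemma \ref{gordon} and \eqref{beta}, they are at least $\beta-L$. The lower limits are at least $-L$ by \eqref{furman}. They are at most $-L$ by \eqref{start}, used near $|m|=n_1/4$ for arbitrarily large base scales and arbitrarily small $\eps$.
\end{proof}

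\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{gordon}, there are no eigenvalues with $L(E)<\beta$, for any $v$ and $x$. There is no absolutely continuous spectrum in $\{L>0\}$. For almost every $x$ this is the Ishii--Pastur theorem \cite{CFKS}, and for every $x$ it follows from \cite{LS}. This proves (i).

In (ii) we may assume $\beta<\infty$. Let $\mathcal G$ be the set of pairs $(v,x)$ for which $v(x+\cdot)$ satisfies the conclusions of the four theorems of \S4, for all rational $\eps$ and all $B$. For fixed values of the discrete parameters, the failure of each conclusion is a closed condition on $(v,x)$. Hence $\mathcal G$ is Borel.

For all $v_0$ and $x$ we have $\PP((v_0+g,x)\in\mathcal G)=1$. By Fubini's theorem, the Borel set
\[
\{v:(v,x)\in\mathcal G\text{ for almost every }x\}
\]
is prevalent.

By Shnol's theorem \cite{CFKS}, the spectral measures are carried by the energies that admit a nonzero solution with $|u(m)|=O(1+|m|)$. For $(v,x)\in\mathcal G$, the proof above shows that every such solution with $L(E)>\beta$ satisfies \eqref{rates}. These energies are therefore eigenvalues, and there are only countably many of them. This proves (ii).
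\end{proof}

\begin{corollary}
Let $d\ge2$ and $\beta(\alpha)=0$. For prevalent $v\in C^\omega_\rho$ and almost every $x$, the operator $H_{v,\alpha,x}$ has Anderson localization on $\{L>0\}$, and its eigenfunctions there satisfy
\[
\lim_{|m|\to\infty}\frac{\ln\|U(m)\|}{|m|}=-L(E).
\]
\end{corollary}

\begin{proof}
For $\beta=0$ the two values in \eqref{rates} coincide.
\end{proof}

\begin{remark}
The hypothesis holds as soon as one coordinate of $\alpha$ is Diophantine. The other coordinates may be arbitrarily Liouville. Thus, for prevalent analytic potentials, small divisors $\|k\cdot\alpha\|$ by themselves never destroy localization. Only simultaneous approximation does.
\end{remark}

\end{document}
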